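# Beyond the min-entropy barrier for systematic data structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garg, He, Li, Papakonstantinou and Yang proved that approximate matrix powering with $r$ bits of redundancy needs $\Omega(n^2/r)$ probes per query, and showed that their lifting method has an inherent limit. We prove a lifting theorem that passes this limit. It runs the query algorithm on a noisy copy of the input and extrapolates in the noise rate. For $r\le n^{2-\Omega(1)}$ it gives $\Omega(n^2\log^2 n/r)$ probes, capped by the cost of the trivial algorithm, even on unweighted graphs. We also determine the complexity, up to constants, when the query order is announced in advance. The method improves by a logarithmic factor the classical $(n^2/r)\log(n/r)$ rigidity bound for explicit matrices over $\mathbb F_2$, and it sharpens the Gál–Miltersen bound for succinct data structures.

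## 1. Introduction

Logarithms are base 2.

In *approximate matrix powering* (AMP), the input is a symmetric substochastic $n\times n$ matrix $M$. A query $(u,v)$ asks for $M^k[u,v]$ within additive error $n^{-\alpha}$. A *systematic* data structure stores $M$ read-only, together with $r$ bits of redundancy that it may read and rewrite for free. A probe reads one entry of $M$, and probes may be adaptive.

The structure receives the $n^2$ queries in some order and answers each before the next. It may use shared randomness and remember earlier queries, but only the $r$ bits carry information about $M$ between queries. For every input and order, each answer must be correct with probability at least $2/3$. The *cost* $t$ is the expected total number of probes divided by $n^2$, maximized over inputs and orders.

There are two versions of the model.

- In the **online** model, future queries are unknown. Ordinary static data structures are a special case.
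- In the **announced** model, the order is known before preprocessing.

Write
$$K=\frac{n^2}{r},\qquad R=\frac{n^2\log n}{r},\qquad U_2=n,\qquad U_k=n^2\quad(k\ge3).$$
With no redundancy, $O(U_k)$ probes suffice.

### Previous results

Garg, He, Li, Papakonstantinou and Yang [GHLPY] lift conditional min-entropy bounds to probe lower bounds in the announced model. They require all answers to be correct simultaneously with high constant probability. For sufficiently large $\alpha$, they prove $t=\Omega(K)$ for AMP when $\log^2n\lesssim r\lesssim n^2$, with $r\gtrsim n\log n$ if $k=2$. They prove the same bound for counting set intersection.

For $r<\frac14n\ln n$, their proof uses real entries and batches of $O(r/\log n)$ queries, so in that range it implicitly gives $\Omega(R)$. They observe that their method cannot exceed $rt=N\log|\mathcal Y|$, for $N$ input cells and answer set $\mathcal Y$. For AMP this limit is $t=O(R)$.

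For explicit problems with $N$ input bits and a set $Q$ of Boolean queries, the long-standing benchmark is
$$t=\Omega\Big(\frac Nr\log\frac{|Q|}r\Big). \tag{1}$$
This is so even for *linear* data structures, where the question is equivalent to matrix rigidity [Fri, SSS, APY, NR]. The bounds for nonlinear structures in [GM, CKL] do not exceed (1). The one exception I know is Alman's recent theorem [Alm]: over $\mathbb F_3$, the Walsh–Hadamard matrix has rigidity $\Omega(N^2)$ at rank $\lfloor\log^2N/80\rfloor$. That result concerns linear structures with redundancy $O(\log^2N)$.

### New results

The lifting theorem is Theorem 5 in Section 2. Its main consequence is the following.

**Theorem 1 (online).** Fix $\alpha>6$. There is $c>0$ such that, for large $n$ and every $2\le k\le n$, every online data structure for AMP satisfies these bounds.

1. If $1\le r\le cn^2\log n$, then $t=\Omega(\min\{U_k,\ R\log R\})$.
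2. If $1\le r\le cn^2$, then $t=\Omega(\min\{U_k,\ K\log^2K\})$. This holds even when $M=\rho I+\gamma W$, with $\rho,\gamma$ fixed and $W$ the adjacency matrix of a graph.

The bound $\Omega(\min\{n,K\log^2K\})$ also holds for computing the parity of $|A_u\cap A_v|$, given $n$ subsets of $[n]$ as bit vectors.

Part 2 concerns $O(n^2)$ input bits and $n^2$ queries, and its proof uses only one bit of each answer. It therefore exceeds (1) by a logarithmic factor, against nonlinear, adaptive, randomized structures.

The online assumption is necessary, as the next theorem shows.

**Theorem 2 (announced).** Fix $\alpha>6$. There is $c>0$ such that, for $2\le k\le n$ and $1\le r\le cn^2\log n$, the optimal cost of AMP in the announced model is $\Theta(\min\{U_k,R\})$. The lower bound holds for row-major order.

**Theorem 3 (rigidity).** There is $c>0$ such that, given $n$ and $1\le r\le cn$, one can construct in deterministic polynomial time a matrix in $\mathbb F_2^{n\times n}$ whose Hamming distance from every matrix of rank at most $r$ is
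$$\Omega\Big(\min\Big\{n^2,\ \frac{n^2}{r}\log^2\frac nr\Big\}\Big).$$

For vectors indexed by a finite set $Q$, write $\langle a,b\rangle=\mathbb E_{i\in Q}\,a_ib_i$. The last result does not require the input to be stored verbatim.

**Theorem 4 (arbitrary succinct structures).** Let $f:\{0,1\}^N\to\{\pm1\}^Q$ satisfy $|\langle f(x),f(x')\rangle|\le\beta$ for all $x\ne x'$, where $0<\beta\le2^{-32}$ and $N\ge1024$. Let $1\le r\le N/256$. Suppose a data structure encodes $x$ in $N+r$ bits and returns each $f(x)_i$ with probability at least $2/3$, using at most $t$ bit probes. Then
$$t=\Omega\Big(\min\Big\{N,\ \frac Nr\log\frac Nr\log\frac1\beta\Big\}\Big).$$
This is optimal as a function of $N,r,\beta$.

The gains are polylogarithmic. I do not improve the set disjointness or approximate distance bounds of [GHLPY].

### Method and credit

Replace each input cell by a random symbol with probability $\eta\gg1/t$. Almost every query then reads a corrupted cell. Nevertheless, at some noise rate in $[\eta,2\eta]$, the outputs retain correlation $2^{-O(\eta t)}$, in absolute value, with the true answers. List decoding can use a polynomially small correlation, which gains one logarithm. The unknown locations of the corrupted cells supply the other.

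Alman's proof [Alm] also combines sparse random vectors, a small surviving correlation, and near-orthogonality. There the correlation survives because of linearity. Here it survives by polynomial extrapolation, which applies to any decision tree. Extrapolation in a noise parameter is familiar from population recovery [MS] and quantum error mitigation [TBG]. Approximation theory was used in a different way for dynamic lower bounds in [LWY].

## 2. The lifting theorem

Let $\Sigma$ be a finite alphabet. The operator $\mathcal N_\eta$ replaces each coordinate of a string, independently with probability $\eta$, by a uniform symbol. Let $f:\Sigma^N\to\{\pm1\}^Q$ map an input to its vector of answers, and let $\mu$ be an input distribution.

**Definition.** Let $X\sim\mu$ and $Y=\mathcal N_\eta X$. The pair $(f,\mu)$ is *$(\eta,\varepsilon,h)$-unpredictable* if there is an event $\mathcal G$, determined by $(X,Y)$, with $\Pr[\mathcal G]\ge1-\varepsilon$ and
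$$\Pr\big[\mathcal G\text{ and }|\langle f(X),v\rangle|>\varepsilon\ \big|\ Y=y\big]\le2^{-h}$$
for all $y$ and all $v\in[-1,1]^Q$.

Compared with the hypothesis of [GHLPY], a noisy copy replaces the partial assignment, and correlation replaces exact prediction.

Consider $s$ independent inputs $X=(X_1,\dots,X_s)\sim\mu^s$. An *$(r,t)$-predictor* consists of a sketch $\sigma(X)\in\{0,1\}^r$ and a decision tree for each sketch value and each $(b,i)\in[s]\times Q$. Each tree has depth at most $t$, has outputs in $[-1,1]$, and may probe all $s$ inputs.

Let $v_b(\sigma,y)\in[-1,1]^Q$ be the vector of outputs for copy $b$ when the trees for $\sigma$ are run on $y$. The predictor's *advantage* is
$$\mathbb E_X\,\mathbb E_{b\in[s]}\,\langle f(X_b),v_b(\sigma(X),X)\rangle .$$

**Theorem 5 (lifting).** Suppose $(f,\mu)$ is $(\eta,\varepsilon,h)$-unpredictable, with $0<\eta\le1/2$ and $2^{-h}\le\varepsilon\le2^{-1700}$. For every $s\ge1$, every $(r,t)$-predictor for $s$ copies with $r\le sh/288$ and advantage at least $1/12$ has
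$$t\ge\frac{\log(1/\varepsilon)}{800\,\eta}.$$

The proof rests on the following lemma.

**Lemma 6 (extrapolation).** Let $(x,T)$ be a finitely supported random pair. Here $x$ is a string over $\Sigma$, and $T$ is a decision tree of depth at most $\tau$ with outputs in $[-1,1]$. Put $g(\xi)=\mathbb E\,T(\mathcal N_\xi x)$, with noise independent of $(x,T)$. If $0<\eta\le1/2$ and $D\ge16\tau\eta$ is a positive integer, then
$$|g(0)|\le2^{-D}+8^D\max_{\xi\in[\eta,2\eta]}|g(\xi)|.$$

*Proof.* The function $g$ is a polynomial. We first show that
$$|g^{(j)}(\xi)|\le(2\tau)^j\qquad(j\ge0,\ \xi\in[0,1]), \tag{2}$$
with $0^0=1$. By averaging, we may fix $(x,T)$. We may also assume that no path probes a coordinate twice.

Use induction on $\tau$. The cases $\tau=0$ and $j=0$ are immediate. Conditioning on whether the root's coordinate is resampled gives $g=(1-\xi)g_0+\xi g_1$, where $g_0,g_1$ are averages of such polynomials for depth $\tau-1$. Hence
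$$g^{(j)}=(1-\xi)g_0^{(j)}+\xi g_1^{(j)}+j\big(g_1^{(j-1)}-g_0^{(j-1)}\big).$$
Its absolute value is at most $(2\tau-2)^j+2j(2\tau-2)^{j-1}\le(2\tau)^j$, which proves (2).

Interpolate $g$ at the $D$ nodes $\xi_l=l\eta/D$, for $l=D+1,\dots,2D$. By the Lagrange remainder formula and (2), the error at $0$ is at most
$$\frac{(2\tau)^D}{D!}\prod_l\xi_l=\Big(\frac{2\tau\eta}D\Big)^D\binom{2D}D\le2^{-D}.$$
In the interpolant's value at $0$, the coefficient of $g(\xi_l)$ has absolute value
$$\prod_{l'\ne l}\frac{l'}{|l'-l|}=\frac Dl\binom{2D}D\binom{D-1}{l-D-1}.$$
These values sum to at most $8^D$. ∎

*Proof of Theorem 5.* Put $a=\lceil s/48\rceil$ and $d=\lfloor\log(1/\varepsilon)/24\rfloor\ge70$.

**Step 1: a statistic that is large without noise.** Let $\theta_b=\langle f(X_b),v_b(\sigma(X),X)\rangle\le1$. With probability at least $1/24$, the average of the $\theta_b$ is at least $1/24$. In that case at least $a$ copies have $\theta_b\ge1/48$.

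So there is a fixed set $B\subseteq[s]$ of size $a$ such that, with probability at least $2^{-s}/24$, every $b\in B$ has $\theta_b\ge1/48$. Define
$$g(\xi)=\mathbb E\prod_{b\in B}\big\langle f(X_b),\,v_b(\sigma(X),\mathcal N_\xi X)\big\rangle^2 .$$
All factors use the same noisy copy of $X$, and the sketch is that of the clean input. Since $s\le48a$,
$$g(0)\ge2^{-s}\,48^{-2a}/24\ge2^{-65a}. \tag{3}$$

**Step 2: the statistic is small with noise.** Let $\xi\in[\eta,2\eta]$. Generate $Y=\mathcal N_\eta X$ and then $Y'=\mathcal N_\zeta Y$, where $(1-\zeta)(1-\eta)=1-\xi$. Then $(X,Y')$ is distributed as $(X,\mathcal N_\xi X)$. Given $(Y,Y')$, the inputs $X_b$ are independent, and each has the law of $X_b$ given $Y_b$.

Let $\mathcal G_b$ be the event from the definition for copy $b$. Call $b\in B$

- *atypical* if $\mathcal G_b$ fails;
- *predicted* if $\mathcal G_b$ holds and $|\langle f(X_b),v_b(\sigma(X),Y')\rangle|>\varepsilon$;
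- *small* otherwise.

One of these classes has at least $a/3$ members. For the atypical class, this has probability at most $2^a\varepsilon^{a/3}$. If it happens for the small class, the product defining $g$ is at most $\varepsilon^{2a/3}$.

For the predicted class, condition on $(Y,Y')$ and take a union bound over sketch values and subsets of $B$. For a fixed value $\sigma$, the vectors $v_b(\sigma,Y')$ are fixed. So by independence the probability is at most $2^r2^a2^{-ha/3}$. This is at most $2^a\varepsilon^{a/6}$, since $r\le ha/6$ and $2^{-h}\le\varepsilon$.

The product always lies in $[0,1]$. Therefore
$$0\le g(\xi)\le3\cdot2^a\varepsilon^{a/6}\le3\cdot2^{a-4ad}.$$

**Step 3: extrapolation.** Fix $X$ and expand the inner products. The product defining $g$ becomes an average of signed products of $2a$ decision trees. Each such product is a tree of depth at most $2at$ with outputs in $[-1,1]$.

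If $t\le d/(32\eta)$, Lemma 6 applies with $\tau=2at$ and $D=ad$. It gives
$$g(0)\le2^{-ad}+3\cdot2^{a-ad}\le2^{-(d-3)a}\le2^{-67a},$$
which contradicts (3). Hence $t>d/(32\eta)\ge\log(1/\varepsilon)/(800\eta)$. ∎

## 3. Three unpredictable problems

We use a standard form of the Johnson bound.

**Lemma 7.** Let $u_1,\dots,u_J\in\{\pm1\}^Q$ have pairwise inner products at most $\varepsilon^2/2$ in absolute value. If some $v\in[-1,1]^Q$ has $|\langle u_j,v\rangle|>\varepsilon$ for all $j$, then $J<2/\varepsilon^2$.

*Proof.* Change signs so that every $\langle u_j,v\rangle$ is positive, and put $u=\sum_ju_j$. Then $J^2\varepsilon^2<\langle u,v\rangle^2\le\langle u,u\rangle\le J+J^2\varepsilon^2/2$. ∎

Let $p$ be a large prime. Put $w=\log p$ and $\varepsilon=p^{-1/100}$, and write $|\cdot|$ for Hamming weight.

Let $P\in\mathbb F_2^{p\times p}$ be the Paley matrix: $P[u,j]=1$ exactly when $u+j$ is a quadratic nonresidue modulo $p$. Write $P_u$ for its $u$-th row. Weil's bound [LN, Theorem 5.41] says that $|\sum_{u\in\mathbb F_p}\chi(F(u))|\le(\deg F-1)\sqrt p$, for the quadratic character $\chi$ and any nonconstant squarefree monic polynomial $F$.

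Given a nonzero $\Delta\in\mathbb F_2^p$, take $F(u)=\prod_{j:\Delta_j=1}(u+j)$. Then $\chi(F(u))=(-1)^{P_u\Delta}$ except at the $|\Delta|$ roots of $F$. Consequently
$$\big|\mathbb E_u(-1)^{P_u\Delta}\big|\le\beta_0:=8w/\sqrt p\qquad\text{whenever }0<|\Delta|\le4w. \tag{4}$$

For a prime $q>2p$, let $C\in\mathbb F_q^{p\times p}$ be the Cauchy matrix $C[u,j]=1/(u+j)$, where $u,j\in[p]$. Every square submatrix of $C$ is nonsingular.

Each of the following problems has a uniform input in $\mathbb F_q^N$.

- **(a)** $q=2$, $N=p$, and $f(x)_u=(-1)^{P_ux}$. Put $h=w^2/4$.
- **(b)** $q=2$, $N=p^2$, the input $x$ is a $p\times p$ matrix, and $f(x)_{u,u'}=(-1)^{P_uxP_{u'}^{\top}}$. Put $h=w^2/4$.
- **(c)** $q>2p$ is prime, $N=p$, and $f(x)_{u,\phi}=\phi((Cx)_u)$, where $\phi$ ranges over all maps $\mathbb F_q\to\{\pm1\}$. Put $h=(w\log q)/4$.

**Lemma 8.** For $p$ above an absolute constant, each problem is $(\eta,\varepsilon,h)$-unpredictable with $\eta=w/(N(1-1/q))$. Consequently, every predictor for $s$ copies with $r\le sh/288$ and advantage at least $1/12$ has depth $\Omega(N)$.

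*Proof.* The consequence follows from Theorem 5, since $\log(1/\varepsilon)/\eta\ge N/200$.

Because $X$ is uniform, $Z=X-Y$ is independent of $Y$. Its coordinates are independent, and each takes any given nonzero value with probability $w/(N(q-1))$. Thus $\mathbb E|Z|=w$.

Call $z$ *typical* if $w/2\le|z|\le2w$. In case (b), also require that no two ones of $z$ share a row or column. Let $\mathcal G$ be the event that $Z$ is typical. Chernoff bounds and a union bound show that $\mathcal G$ fails with probability at most $2e^{-w/8}+w^2/p\le\varepsilon$. Each typical $z$ satisfies
$$\Pr[Z=z]\le\Big(\frac w{N(q-1)}\Big)^{w/2}. \tag{5}$$

Fix $y$ and $v$, and let $\mathcal L$ be the set of typical $z$ with $|\langle f(y+z),v\rangle|>\varepsilon$. We must show $\Pr[Z\in\mathcal L]\le2^{-h}$. For distinct typical $z,z'$, put $\Delta=z-z'$ and $\kappa=\langle f(y+z),f(y+z')\rangle$. Note that $0<|\Delta|\le4w$.

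*Case (a).* By (4), $|\kappa|\le\beta_0\le\varepsilon^2/2$. Lemma 7 and (5) give $\Pr[Z\in\mathcal L]\le2\varepsilon^{-2}(w/p)^{w/2}\le2^{-h}$.

*Case (b).* Here $\kappa=\mathbb E_{u,u'}(-1)^{P_u\Delta P_{u'}^\top}$. The vector $\Delta P_{u'}^\top$ has weight at most $4w$, so (4) gives
$$|\kappa|\le\beta_0+\Pr_{u'}[\Delta P_{u'}^\top=0].$$
For a uniform row vector $\lambda\in\mathbb F_2^p$, the vector $\lambda\Delta$ has weight at most $4w$ and vanishes with probability $2^{-\operatorname{rank}\Delta}$. By (4) again,
$$\Pr_{u'}[\Delta P_{u'}^\top=0]=\mathbb E_\lambda\mathbb E_{u'}(-1)^{\lambda\Delta P_{u'}^\top}\le2^{-\operatorname{rank}\Delta}+\beta_0.$$

Each row and column of $\Delta$ has at most two ones. A basis chosen among its rows meets every nonzero column, so there are at most $2\operatorname{rank}\Delta$ nonzero columns. Hence $|\Delta|\le4\operatorname{rank}\Delta$. If $|\Delta|>w/8$, we get $|\kappa|\le p^{-1/32}+2\beta_0\le\varepsilon^2/2$.

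Take a maximal subset of $\mathcal L$ with pairwise distances greater than $w/8$. By Lemma 7 it has fewer than $2\varepsilon^{-2}$ elements. Every member of $\mathcal L$ is within distance $w/8$ of one of them. Hence
$$\Pr[Z\in\mathcal L]\le2\varepsilon^{-2}(p^2+1)^{w/8}(w/p^2)^{w/2}\le2^{-h}.$$

*Case (c).* Averaging over $\phi$ gives $\kappa=\Pr_u[(C\Delta)_u=0]$. Since all square submatrices of $C$ are nonsingular, $C\Delta$ has fewer than $|\Delta|$ zeros. So $0\le\kappa\le4w/p\le\varepsilon^2/2$. Lemma 7 and (5) give $\Pr[Z\in\mathcal L]\le2\varepsilon^{-2}q^{-w/2}\le2^{-h}$. ∎

## 4. Matrix powering: proof of Theorem 1

Put $\delta=\min\{(\alpha-6)/10,\,1/2\}$ and $m=\lfloor n/4\rfloor$. Let $V_0,\dots,V_3\subseteq[n]$ be disjoint intervals of length $m$. As in [GHLPY], we use a very lazy walk on a layered graph.

**Lemma 9.** Let $\ell\in\{2,3\}$, $k\ge\ell$ and $2\le q\le n^\delta$. Given $W_1,\dots,W_\ell\in\{0,\dots,q-1\}^{m\times m}$, let $W$ be the symmetric matrix with $W_j$ on $V_{j-1}\times V_j$, its transpose on $V_j\times V_{j-1}$, and zeros elsewhere. Put
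$$M=\rho I+\gamma W,\qquad\rho=1-\frac1{2k},\qquad\gamma=\frac1{8kq^3n^2}.$$
Then $M$ is symmetric and substochastic. For large $n$, any correct AMP answer at $(u,v)\in V_0\times V_\ell$ determines the integer $(W_1\cdots W_\ell)[u,v]$.

*Proof.* Row sums are at most $\rho+\gamma qn\le1$. We have $M^k=\sum_j\pi_jW^j$, where $\pi_j=\binom kj\rho^{k-j}\gamma^j$ and $\pi_{j+1}\le2k\gamma\,\pi_j$.

The entry $W^j[u,v]$ vanishes unless $j\in\{\ell,\ell+2,\dots\}$. It equals $(W_1\cdots W_\ell)[u,v]$ for $j=\ell$, and it is always at most $q^jn^{j-1}$. So the terms with $j>\ell$ contribute at most
$$\pi_\ell\sum_{i\ge1}(4q^3n^2)^{-2i}q^{\ell+2i}n^{\ell+2i-1}\le\pi_\ell/15.$$
Also $\pi_\ell\ge\frac12(24q^3n^2)^{-3}\ge4n^{-\alpha}$ for large $n$, because $6+9\delta<\alpha$. Dividing the answer by $\pi_\ell$ and rounding therefore gives the required integer. ∎

**Embedding many copies.** Choose a problem from Section 3 with $p\le m$ and $q\le n^\delta$. Put $\nu=\lfloor m/p\rfloor$, and let $X$ be uniform in $\mathbb F_q^{\nu p\times\nu p}$. Identify $\mathbb F_q$ with $\{0,\dots,q-1\}$ and pad matrices with zeros. Apply Lemma 9 to the following product:

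- $(I_\nu\otimes P)X$ for problem (a);
- $(I_\nu\otimes P)X(I_\nu\otimes P)^\top$ for problem (b), which needs $k\ge3$;
- $(I_\nu\otimes C)X$ for problem (c).

The matrix $X$ splits into $s=(\nu p)^2/N=\Omega(n^2/N)$ independent inputs. These are column segments of length $p$ in (a) and (c), and $p\times p$ blocks in (b).

Let $H$ be the set of $(\nu p)^2=\Omega(n^2)$ AMP queries corresponding to entries of the product. Their answers, decoded and reduced modulo $q$, give the answers for all $s$ copies. In (c) we then apply $\phi$, which costs no probes. A probe to $M$ is simulated by at most one probe to $X$.

**From a data structure to a predictor.** Take an online structure of cost $t$. Present $H$ in uniformly random order, followed by the other queries. At some step $j\le|H|/2$, the expected number of probes is $t_j=O(t)$.

At that step, output $0$ if the query would use more than $6t_j$ probes. By Markov's inequality this has probability at most $1/6$. Otherwise output the sign decoded from the answer, using a uniform $\phi$ in case (c). The expected product of this output with the true sign is at least $2/3-1/3-1/6=1/6$.

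Fix the random coins and the first $j-1$ queries so that this expectation remains at least $1/6$. These choices are independent of $X$. Because the structure is online, its memory before step $j$ is now an $r$-bit function of $X$ alone. The $j$-th query is uniform on at least half of $H$.

Output $0$ on the rest of $H$. This gives an $(r,O(t))$-predictor with advantage at least $1/12$. By Lemma 8, there is an absolute constant $c_1>0$ such that
$$r\le c_1n^2h/N\quad\Longrightarrow\quad t=\Omega(N). \tag{6}$$

**Part 2.** Use (a) if $k=2$ and (b) if $k\ge3$. In both cases $W$ is the adjacency matrix of a graph and $h=\Theta(\log^2N)$. The condition in (6) holds whenever $N/\log^2N$ is at most a small constant times $K$.

By Bertrand's postulate, we can choose $p\le m$ satisfying this condition with $N=\Theta(\min\{U_k,K\log^2K\})$. Since $K\ge1/c$, taking $c$ small makes $p$ large enough for Lemma 8.

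For set intersection, take the rows of $I_\nu\otimes P$ and the columns of $X$ as the sets. The same proof applies.

**Part 1.** Suppose first that $R>n^{\delta/2}$. Then $\log K$ and $\log R$ are both $\Theta(\log n)$. So $R\log R=\Theta(K\log^2K)$, and Part 2 applies.

Otherwise use (c) with a prime $q\in[n^\delta/2,n^\delta]$. Now $h=\Theta(\log p\log n)$, so the condition in (6) holds for some prime $p=\Theta(R\log R)$. For large $n$, this prime satisfies $2p<q$ and $p\le m$. It is large enough because $R\ge1/c$. ∎

## 5. Announced queries: proof of Theorem 2

**Upper bound.** A rounded answer takes $O(\log n)$ bits. If the memory can hold at least one answer, read all of $M$, store the next $\Theta(r/\log n)$ answers, and repeat when they run out. This costs $O(R)$ per query. Otherwise $R=\Omega(n^2)$. The bound $O(U_k)$ is trivial.

**Lower bound.** Take a prime $q\in[n^\delta/2,n^\delta]$. For large $n$ we have $q\ge256$.

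For each $1\le b\le m/4$, there is $G\in\mathbb F_q^{b\times m}$ such that every nontrivial combination of its rows has weight greater than $m/2$. Indeed, a random $G$ fails with probability at most $q^b2^mq^{-m/2}<1$.

Let $A$ consist of $\lfloor m/b\rfloor$ stacked copies of $G$, padded to size $m\times m$. Let $X$ be uniform in $\mathbb F_q^{m\times m}$. Apply Lemma 9 to one of two products.

- **(i)** The product is $AX$. A *batch* consists of the $L=bm$ entries belonging to one copy of $G$.
- **(ii)** If $k\ge3$, the product is $JXA^\top$, where $J$ is the all-ones matrix. A batch consists of the $L=b$ entries in one row belonging to one copy of $G$.

In both cases there are $\Omega(n^2/L)$ batches. In row-major order they occupy disjoint time intervals.

Fix a batch, and condition on the values of at most $m^2/8$ entries of $X$. We claim that at least $3L/4$ of its answers remain independent and uniform modulo $q$.

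In (i), at least $3m/4$ columns have at most $m/2$ fixed entries. In each such column, every nontrivial combination of the $b$ answers involves a free entry. Different columns are independent. In (ii), every nontrivial combination of the answers involves more than $m^2/2$ entries of $X$, and hence a free one. This proves the claim.

For fixed coins and a fixed initial memory value, the handling of a batch is a decision tree on $X$. Apply the claim at each leaf of depth at most $m^2/8$. The probability that the tree stops by that depth with at least $L/2$ correct answers is at most $2^Lq^{-L/4}\le q^{-L/8}$.

Put $L_0=\lceil8(r+3)/\log q\rceil$ and suppose $L\ge L_0$. A union bound over the $2^r$ memory values bounds the probability of this event by $1/8$ for the actual data structure.

The expected number of wrong answers in the batch is at most $L/3$. So at least $L/2$ answers are correct with probability at least $1/3$. Each batch therefore uses more than $m^2/8$ probes with probability at least $1/3-1/8$. Summing over batches gives $t=\Omega(n^2/L)$.

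If $k\ge3$ and $L_0\le m/4$, use (ii) with $b=L_0$. Otherwise use (i) with $b=\lceil L_0/m\rceil$, which is at most $m/4$ when $c$ is small. Then $L=O(L_0)$ for $k\ge3$, and $L=O(L_0+n)$ for $k=2$. Since $L_0=O(1+r/\log n)$, we obtain $t=\Omega(\min\{U_k,R\})$. ∎

## 6. Rigidity: proof of Theorem 3

By Bertrand's postulate, choose a prime $p\le n$ with $p=\Theta(\min\{n,\frac nr\log^2\frac nr\})$, small enough that $s=\lfloor n/p\rfloor$ satisfies $r\le s\log^2p/1152$. For small $c$, this prime is large enough for Lemma 8. Let $A=I_s\otimes P$. The required matrix is $A$ padded with zeros, which cannot decrease rigidity.

Suppose $A=A_0+E$ with $\operatorname{rank}A_0\le r$. An $r$-bit sketch of $x$ determines $A_0x$. Then $(Ax)_u$ can be computed by probing the support of row $u$ of $E$.

There are $sp\ge n/2$ rows, so at least half of the rows of $E$ have weight at most $4|E|/n$. Answer these queries exactly and output $0$ on the others. This is a predictor for $s$ copies of problem (a) with advantage at least $1/2$. Lemma 8 gives $|E|=\Omega(np)$. ∎

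## 7. Arbitrary succinct structures: proof of Theorem 4

Put $S=N+r$ and $\lambda=\log(1/\beta)$. By increasing $\beta$, we may assume $32\le\lambda\le N/32$. This changes the claimed bound by at most a constant factor. Set
$$w_0=\frac{4r}{\log(N/r)},\qquad w=\max\{w_0,4\lambda\},\qquad\eta=\frac{2w}S\le\frac14 .$$
The function $z\mapsto\frac z2\log\frac S{2z}$ increases on $(0,S/8]$. At $z=w_0$ it is at least $2r$, since $2w_0\le r$. At $z=4\lambda$ it is at least $4\lambda$. Therefore
$$\eta^{w/2}\le2^{-r-2\lambda}. \tag{7}$$

Let $X$ be uniform. Fix the coins so that the encoding $e(x)$ and the output vector $v(y)$ on memory $y$ satisfy $g(0)\ge1/3$, where
$$g(\xi)=\mathbb E\,\langle f(X),v(\mathcal N_\xi e(X))\rangle .$$

Let $\xi\in[\eta,2\eta]$ and $Y=\mathcal N_\xi e(X)$. Each bit is flipped with probability $\xi/2\in[\eta/2,\eta]$. The probability of fewer than $w/2$ flips is at most $e^{-w/8}\le\sqrt\beta$.

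By Lemma 7, at most $2^S/\beta$ pairs $(x,y)$ satisfy $|\langle f(x),v(y)\rangle|>\sqrt{2\beta}$. Each pair with $|e(x)-y|\ge w/2$ occurs as $(X,Y)$ with probability at most $2^{-N}\eta^{w/2}$. By (7), the pairs with both properties have total probability at most $\beta$. Hence
$$|g(\xi)|\le\sqrt{2\beta}+\sqrt\beta+\beta\le4\sqrt\beta .$$

Take $D=\lfloor\lambda/8\rfloor\ge4$. If $16t\eta\le D$, Lemma 6 gives $g(0)\le5\cdot2^{-D}<1/3$, a contradiction. Thus $t>D/(16\eta)=\Omega(\lambda N/w)$, which is the claimed bound.

**Optimality.** The Gilbert–Varshamov bound gives a code $e:\{0,1\}^N\to\{0,1\}^S$ with distance $d_0=\Omega(r/\log(N/r))$. Put $t=\lceil(S/d_0)\ln(1/\beta)\rceil$. A query specifies positions $j_1,\dots,j_t$ and bits $b_1,\dots,b_t$, and asks for $(-1)^{\sum_ib_ie(x)_{j_i}}$.

The answer vectors of distinct inputs have inner product $(1-|e(x)-e(x')|/S)^t\le\beta$. Storing $e(x)$ answers each query with $t$ probes, and storing $x$ answers it with $N$ probes. ∎

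**Example.** Consider evaluating a polynomial of degree less than $d$ over a binary field of size $\Theta(d^2)$. The input has $N=\Theta(d\log d)$ bits. Composing each answer with every sign map $\phi$, as in problem (c), gives $\beta=O(1/d)$. Theorem 4 yields
$$t=\Omega\Big(\min\Big\{N,\ \frac Nr\log\frac Nr\log N\Big\}\Big).$$
Gál and Miltersen [GM] proved $\Omega(N/r)$ for this problem.
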